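\documentclass{scrartcl}
\usepackage{amsmath,amssymb,amsthm}

\newcommand*\RR{\mathbf{R}}
\newcommand*\CC{\mathbf{C}}
\newcommand*\PP{\mathbf{P}}
\newcommand*\Cut{\mathcal{X}}
\newcommand*\id{\mathrm{id}}
\newcommand*\Shake{\textsc{shake}}
\newcommand*\Rattle{\textsc{rattle}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\title{A Generalisation of the Artin--Mazur Theorem to Flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Artin and Mazur proved in 1965 that maps whose isolated periodic points grow at most exponentially in number are dense, and they asked for a corresponding result for vector fields.
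The question is answered here.
On every closed manifold, a $C^\infty$-dense set of vector fields have only nondegenerate periodic orbits, and at most $e^{CT}$ of them with period at most~$T$.

The proof builds a numerical method, defined by polynomials and one cutoff function, which gives the exact return maps of a nearby flow.
Like \Shake{} and \Rattle{}, the method uses redundant variables and enforces constraints by sliding along fibres.
The cutoff is smooth, and it is polynomial outside sets that orbits seldom visit.
\end{abstract}

\begin{description}
\item[Keywords] Periodic orbits $\cdot$ Artin--Mazur theorem $\cdot$ Fibre mappings $\cdot$ Dynamical zeta functions
\item[Mathematics Subject Classification (2020)] 37C35 $\cdot$ 37C27 $\cdot$ 37C20 $\cdot$ 65P99
\end{description}

\tableofcontents

\section{Introduction}\label{sec:intro}

The theorem of Artin and Mazur~\cite{AM} states that, for a dense set of diffeomorphisms of a closed manifold, the number of isolated points of period~$n$ grows at most exponentially in~$n$.
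Kaloshin~\cite{Ka99} showed that all periodic points may in addition be taken to be hyperbolic.
Much faster growth is generic in some open sets~\cite{Ka00}, and even occurs throughout locally generic families~\cite{Be}.

Artin and Mazur also asked whether periodic orbits grow at most exponentially for a dense class of vector fields.
This is known in special situations, such as orientable surfaces~\cite{Pe} and the class of Axiom~A flows~\cite{Bo}.
To our knowledge the general question has remained open.
In this paper we answer it in every dimension, in the $C^\infty$ topology, and with equilibria allowed.

Our construction has a parallel in the analysis of \Shake{} and \Rattle{} by McLachlan, Modin, Verdier and Wilkins~\cite[\S\,4]{MMVW}.
They observe that these integrators enforce constraints by sliding along fibres, and that a slide sends a whole fibre to one point.
Errors along the fibres are therefore erased, and the output can be post-processed without affecting later steps.
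We use a similar mechanism to remove the relations between the return maps of a flow.
No symplectic form is involved.

Throughout, $M$ is a closed smooth manifold of dimension $d+1\geq2$.
The letters $C$ and $c$ denote positive constants that may change from line to line.
The rest of this section explains the construction and states the results.

\paragraph{Problem formulation}
For a vector field $Y$, let $N_Y(T)$ be the number of nonconstant periodic orbits of least period at most~$T$.
A periodic orbit is \emph{nondegenerate} if no eigenvalue of its linearised Poincar\'e map is a root of unity.
Given a smooth vector field $X$, an integer $r\geq1$ and $\varepsilon>0$, we look for a smooth $Y$, with only nondegenerate periodic orbits, such that
\begin{equation}\label{eq:goal}
\|Y-X\|_{C^r}<\varepsilon,\qquad N_Y(T)\leq e^{CT}\quad\text{for all }T>0 .
\end{equation}

For maps, one approximates by an algebraic map and applies B\'ezout's theorem.
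An algebraic vector field, however, usually has a transcendental flow.
One may instead choose local sections $D_j$ and approximate the maps $h_{jk}$ that follow the flow from $D_j$ to~$D_k$.
But an orbit near the edge of a section may or may not cross it.
The approximations must therefore respect relations such as $h_{02}=h_{12}\circ h_{01}$, and independent polynomial approximations do not.

\paragraph{Sliding along fibres}
We treat the relations as constraints.
The method carries a separate prediction for each coming crossing.
At a crossing, the current position is held fixed, and the other predictions slide towards the values that it prescribes.
The slide is complete near the centre of a section and absent near its edge.

\begin{example}
Let $p_{jk}$ be polynomials close to $h_{jk}$, and let $\rho$ be a cutoff on~$D_1$.
Starting from $x_0\in D_0$, the method gives
\[
x_1=p_{01}(x_0),\qquad x_2=p_{02}(x_0)+\rho(x_1)\bigl(p_{12}(x_1)-p_{02}(x_0)\bigr).
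\]
Where $\rho=0$, the section $D_1$ is invisible.
Where $\rho=1$, the point $x_1$ alone determines the future.
No relation between the polynomials is needed.
\end{example}

\paragraph{Choice of the cutoff}
A smooth cutoff is not algebraic.
We obtain ours as a limit of piecewise polynomials of increasing smoothness and degree, each differing from its predecessor only near the knots.
After a generic perturbation, an orbit meets the knots in at most $d$ steps.
The pieces of high degree can then be made so rarely visited that B\'ezout's bound stays exponential.

\paragraph{Main results}
We prove the following.
\begin{enumerate}
\item For every admissible smooth cutoff, the sliding method describes all periodic orbits of a smooth vector field close to~$X$. (Theorem~\ref{thm:flow})
\item For a piecewise polynomial cutoff and almost every value of finitely many parameters, the cycles of the method are nondegenerate and avoid the knots. (Theorem~\ref{thm:generic})
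\item Problem~\eqref{eq:goal} has a solution for every $M$, $X$, $r$ and~$\varepsilon$. (Theorem~\ref{thm:main})
\end{enumerate}

\section{Sections of a Flow}\label{sec:sections}

This section fixes the local sections and approximates the maps between them.

After a $C^\infty$-small perturbation, $X$ has finitely many equilibria, with hyperbolic nonresonant linear parts.
By Sternberg's theorem~\cite{St}, $X$ is then linear in a $C^\infty$ chart about each of them.
We keep this $X$ fixed and write $\varphi_t$ for its flow.

Let $\Lambda$ be the set of points that tend neither to a sink as $t\to\infty$ nor to a source as $t\to-\infty$.
It is compact and invariant.

\begin{remark}\label{rk:Lambda}
Points outside a given neighbourhood of $\Lambda$ reach a small trapping ball about a sink or a source in bounded forward or backward time.
Hence, if $Y$ equals $X$ on these balls and is $C^0$-close enough to~$X$, all periodic orbits of $Y$ lie in that neighbourhood.
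\end{remark}

\subsection{Saddles}

\begin{definition}
A \emph{section} is a compact hypersurface with boundary $D_j\subset M$, transverse to $X$ and identified with a compact domain in~$\RR^d$, together with a nonconstant polynomial $\ell_j$ that equals $-1$ on~$\partial D_j$.
\end{definition}

For a family of disjoint sections we write $\ell$ for the resulting function on their union~$D$, and we put $D^\lambda=\{x\in D:\ell(x)\geq\lambda\}$.

Near a saddle, choose linear coordinates $(\xi_s,\xi_u)$ in which the Euclidean norms $|\xi_s|$ and $|\xi_u|$ respectively decrease and increase at exponential rates.
Scale them so that the boxes $\{|\xi_s|\leq1,\ |\xi_u|\leq1\}$ lie inside the charts and are disjoint.
The \emph{entrance} and the \emph{exit} are
\[
\Sigma^-=\{|\xi_s|=1,\ |\xi_u|\leq\tfrac12\},\qquad
\Sigma^+=\{|\xi_s|\leq\tfrac12,\ |\xi_u|=1\}.
\]
The map $\xi\mapsto\bigl(\sqrt{1+\xi_{u,1}}\,\xi_s,\ \xi_{u,2},\ \xi_{u,3},\dots\bigr)$ embeds $\Sigma^-$ in~$\RR^d$, and $\xi_u$ is polynomial in these coordinates.
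Thus $\Sigma^-$ is a section with $\ell=3-16|\xi_u|^2$.
We treat $\Sigma^+$ in the same way, with $s$ and $u$ exchanged.

Let $B(a)$ be the union, over all boxes, of the local stable and unstable manifolds and of the orbit segments that traverse the box after entering with $|\xi_u|\leq a$.
This is a compact neighbourhood of the saddles.
Fix $a$ so small that orbits enter and leave $B(3a)$ only through points of $\Sigma^\pm$ with $\ell>2$.

\subsection{Free Segments}

An orbit segment is called \emph{free} if none of its points, except possibly its endpoints, lies in~$D^2$.
The next lemma adapts a construction of Bowen and Walters~\cite{BW}.

\begin{lemma}\label{lem:sections}
The entrances and exits can be completed to a finite family of disjoint sections with the following properties.
\begin{enumerate}
\item The added sections do not meet $B(2a)$.
\item No free segment in $\Lambda$ meets a section twice.
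\item The orbit of a point of $\Lambda$ meets $D^2$ at a positive time, unless the point lies on the local stable manifold of a saddle.
\end{enumerate}
\end{lemma}

\begin{proof}
No periodic orbit stays near an equilibrium, so the periods have a positive lower bound.
Choose $\tau>0$ below this bound and below the return times of the sections~$\Sigma^\pm$.
Let
\[
E=\bigl\{\,y\in\Lambda:\varphi_t(y)\notin\operatorname{int}B(3a)\text{ for }|t|\leq\tau/3\,\bigr\}.
\]
This compact set contains no equilibrium and is disjoint from $B(2a)$.

A small enough transverse disc through a point of $E$ avoids $B(2a)$ and has no return within time~$\tau$.
Nor is it met twice by a segment contained in $B(3a)$.
Indeed, $|\xi_u|^2-|\xi_s|^2$ increases by at least a fixed amount along such a segment if it starts outside $B(2a)$ and lasts longer than~$\tau$.
Choose finitely many such discs, with compact subsets of their interiors that together meet $\varphi_{(-\tau/6,\tau/6)}(y)$ for every $y\in E$.

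We make the discs disjoint one at a time.
An orbit meets the sections already chosen at isolated times.
Each interior point of the current disc can therefore be moved off them, together with a small disc centred at it, by flowing for an arbitrarily short time.
The concentric discs of half the radius cover the chosen compact subset, and finitely many suffice.
Distinct times make the moved discs disjoint, and short times preserve the properties above.
Identify each moved disc with the unit ball and put $\ell=3-4|x|^2$.
Then $D^2$ meets $\varphi_{(-\tau/3,\tau/3)}(y)$ for every $y\in E$.

A free segment in $\Lambda$ either lies in $B(3a)$ or has its interior disjoint from $B(3a)$.
In the second case it lasts less than~$\tau$, since otherwise its midpoint would lie in~$E$.
This proves the second assertion.
It also shows that a free forward half-orbit stays in a box, which proves the third.
\end{proof}

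\subsection{Predictors}

For $j\neq k$, let $U_{jk}$ be the set of interior points of $D_j$ whose forward orbit meets $D_k$, and does so first at an interior point.
This set is open, and the first hit map $h_{jk}\colon U_{jk}\to D_k$ is smooth.

By a \emph{spline} we mean a piecewise polynomial function on $\RR$ with finitely many knots.
Fix a $C^r$ spline $\chi_0$ with knots in $(0,1)$, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$.
The set of \emph{admissible cutoffs} is
\[
\Cut=\bigl\{\,\chi\in C^r(\RR):\chi=\chi_0\text{ outside }(0,1),\ \|\chi-\chi_0\|_{C^r}\leq1\,\bigr\}.
\]

We approximate each $h_{jk}$ by a \emph{predictor}~$p_{jk}$.
It is a polynomial map, except for the map $h$ from the entrance to the exit of a saddle.
There we take
\begin{equation}\label{eq:saddle}
p=\sum_{m\geq0}\psi_m\,p_m,\qquad
\psi_0=\chi(L_0),\quad \psi_m=\chi(L_m)-\chi(L_{m-1}),
\end{equation}
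where $L_m=2^m|\xi_u|^2/a^2-1$ and the $p_m$ are polynomial maps.
The $\psi_m$ add up to $1$ where $\xi_u\neq0$.
For $m\geq1$, the support of $\psi_m$ lies in the shell
\[
S_m=\bigl\{\,2^{-m}\leq|\xi_u|^2/a^2\leq2^{2-m}\,\bigr\}\subset\Sigma^- .
\]
We write $h^{-1}$ for the inverse of the passage through $B(3a)$.

\begin{lemma}\label{lem:predictors}
Let $K_{jk}\subset U_{jk}$ be compact and let $\delta>0$.
The polynomials can be chosen, with $\deg p_m\leq C^{m+1}$, so that the following holds for every $\chi\in\Cut$.
\begin{enumerate}
\item $\|p_{jk}-h_{jk}\|_{C^r(K_{jk})}\leq\delta$.
\item At each saddle, $p\circ h^{-1}$ extends by the identity on $\{\xi_s=0\}$ to a $C^r$ map on $\Sigma^+\cap B(2a)$ that is $\delta$-close to the identity in~$C^r$.
The extension is $C^\infty$ if $\chi$ is.
\end{enumerate}
\end{lemma}

\begin{proof}
The polynomial predictors and $p_0$ come from the Weierstrass theorem in~$C^r$.
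Let $m\geq1$.

On $S_m$ the passage time lies between $cm$ and~$Cm$.
Near any point, $h$ is the linear flow for a fixed such time, followed by the smooth local projection onto $\Sigma^+$ along orbits.
A similar description applies to~$h^{-1}$.
Hence there is an integer $b$, independent of $q$ and~$m$, such that $h$ on $S_m$ and $h^{-1}$ on $h(S_m)$ have $C^q$ norms at most $C_q2^{bqm}$.
Also, $|\xi_s|\geq c\,2^{-bm}$ on $h(S_m)$.

Multiply $h$ by a fixed smooth function of $2^m|\xi_u|^2/a^2$ that equals $1$ near $[1,4]$ and is supported in $(\frac12,8)$.
This gives a smooth map $f_m$ on $\RR^d$ with $\|f_m\|_{C^q}\leq C_q2^{bqm}$, after enlarging~$b$.
Place $\Sigma^-$ inside a cube $(-R,R)^d$, substitute $x_i=R\cos\theta_i$, and truncate the Fourier series of $f_m$ at frequency~$\nu$.
The result is a polynomial $p_m$ of degree at most $d\nu$ with
\[
\|p_m-h\|_{C^q(S_m)}\leq C_{q,q'}\,\nu^{q+d-q'}\,2^{bq'm},\qquad q'>q+d .
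\]
Take $\nu=\nu_02^{(b+1)m}$.
Since $q'$ is arbitrary, the error is at most $C_{q,k}\nu_0^{-1}2^{-km}$ for all $q$ and~$k$.

Now $p-h=\sum_m\psi_m(p_m-h)$, at most three terms are nonzero at any point, and $\|\psi_m\|_{C^q}\leq C_q2^{qm}\|\chi\|_{C^q}$.
Both $C^r$ estimates follow for large $\nu_0$ and accurate~$p_0$.
Moreover, the derivatives of $(p-h)\circ h^{-1}$, up to the order of smoothness of~$\chi$, vanish faster than every power of~$|\xi_s|$.
This gives the smoothness of the extension.
\end{proof}

\section{The Sliding Method}\label{sec:method}

Here we define the method and show that it is realised by a vector field.

\subsection{Fibres and Constraints}

Besides $\chi$, the method has a finite-dimensional parameter $g=(g_j)$.
Each $g_j$ acts on $\RR^d$ by one real M\"obius transformation in each coordinate.
We let $g$ range over a small closed ball $G$ about the identity, so that the poles are far from the sections.

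\begin{definition}[Sliding method]\label{def:method}
Let $j_0,\dots,j_s$ be distinct labels of sections, and abbreviate $p_{j_ij_k}$ and $h_{j_ij_k}$ to $p_{ik}$ and~$h_{ik}$.
Given $x_0\in D_{j_0}$, set $z_k=p_{0k}(x_0)$ for $k=1,\dots,s$.
Then, for $i=1,\dots,s$, put
\[
x_i=g_{j_i}(z_i),\qquad \rho_i=\chi\bigl(\ell_{j_i}(x_i)\bigr),\qquad
z_k\leftarrow z_k+\rho_i\bigl(p_{ik}(x_i)-z_k\bigr)\quad(k>i).
\]
\end{definition}

At crossing $i$, the constraint manifold is given by $z_k=p_{ik}(g_{j_i}(z_i))$ for $k>i$.
Each fibre $\{z_i=\text{const}\}$ meets it once, and the state slides the fraction $\rho_i$ of the way to that point.
With $\rho_0=1$, the final values are
\begin{equation}\label{eq:closed}
x_i=g_{j_i}(z_i),\qquad
z_i=\sum_{l<i}\rho_l\prod_{l<k<i}(1-\rho_k)\;p_{li}(x_l).
\end{equation}

The $x_i$ need not lie on an orbit of any flow.
To obtain one we post-process them, setting $y_0^+=x_0$ and
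\begin{equation}\label{eq:post}
y_i^-=h_{i-1,i}(y_{i-1}^+),\qquad y_i^+=y_i^-+\rho_i\,(x_i-y_i^-).
\end{equation}
The transcendental maps $h_{jk}$ occur only here, and they have no influence on~\eqref{eq:closed}.
The next lemma is immediate from the definitions.

\begin{lemma}\label{lem:fibre}
Consider a run of the method and its post-processing.
\begin{enumerate}
\item If $\rho_i=1$, the rest of the run is the run on the list $j_i,\dots,j_s$ started at~$x_i$.
\item Let $0<i<s$. If $\rho_i=0$ and $h_{i,i+1}\circ h_{i-1,i}=h_{i-1,i+1}$ at $y_{i-1}^+$, then deleting $j_i$ from the list leaves the other values unchanged.
\end{enumerate}
\end{lemma}

\subsection{Blocks and Cycles}

Let $O^-$ be the union of the sets $\Sigma^-\cap\{|\xi_u|<a\}$.
Take a point $x_*$ of the compact set $(\Lambda\cap D^{3/2})\setminus O^-$ and follow its orbit to the next point of~$D^2$.
By Lemma~\ref{lem:sections} that point exists, and the sections whose interiors are crossed have distinct labels $j_0,\dots,j_s$.

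Choose a closed ball $Q\subset\{\ell>1\}$ centred at $x_*$ so small that, for $x\in Q$, the neighbouring segment starting at $x$ has these properties:
\begin{itemize}
\item it crosses $D_{j_0},\dots,D_{j_s}$ in this order, at interior points $H_i(x)$, and each $H_i$ is an embedding of~$Q$;
\item it meets no section twice, and meets the unlisted sections only where $\ell<-\frac12$;
\item it ends at a point with $\ell>\frac74$.
\end{itemize}
We call the list, together with $Q$, a \emph{route}.
Write $\lambda Q$ for the concentric ball scaled by~$\lambda$.
Fix finitely many routes such that $O^-$ and the interiors of the balls $\frac12Q$ cover $\Lambda\cap D^{3/2}$.

Apply Lemma~\ref{lem:predictors} with sets $K_{jk}$ that contain a neighbourhood of $H_l(Q)$ whenever $j=j_l$ precedes $k$ on a route.
In this section, $o(1)$ denotes a quantity that tends to zero with $\delta$ and the radius of~$G$, uniformly in $\chi\in\Cut$.
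The $\rho_i$ stay bounded in $C^r$ and multiply small differences.
Induction along a route therefore gives
\begin{equation}\label{eq:close}
\|x_i-H_i\|_{C^r(Q)}+\|y_i^\pm-H_i\|_{C^r(Q)}=o(1),
\end{equation}
where the values are regarded as functions of~$x_0$.

\begin{definition}
A \emph{block} $\beta$ consists of a list, a compact domain $Q_\beta$ and a weight~$w_\beta$.
There are two kinds:
\begin{enumerate}
\item each route, with $Q_\beta=\frac12Q$ and $w_\beta=1$;
\item for each saddle and each $m\geq0$, the list $\Sigma^-,\Sigma^+$, with $Q_\beta=\{2^{-m-1}\leq|\xi_u|^2/a^2\leq2^{-m}\}$ and $w_\beta=m+1$.
\end{enumerate}
The method defines a map $f_\beta\colon x_0\mapsto x_s$ near~$Q_\beta$.
\end{definition}

A \emph{step} is a pair $(\beta,x)$ with $x\in Q_\beta$.
A \emph{chain} is a finite sequence of steps, each starting on the section and at the point where the preceding one ends.
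Its weight is the sum of the weights of its blocks.
A \emph{cycle} is a chain that ends where it starts.
It is \emph{nondegenerate} if $1$ is not an eigenvalue of the derivative of the composed map there.

\begin{remark}\label{rk:complexity}
The number of blocks of each weight is bounded, and so is the length of their lists.
On each block, only boundedly many terms of~\eqref{eq:saddle} contribute, and we discard the others.
Then $z_i$ in~\eqref{eq:closed} is a polynomial of degree at most $C^{w_\beta}$ in $x_0,\dots,x_{i-1}$ and in boundedly many numbers $\chi(L(x_l))$.
Here $l<i$, and $L$ is a nonconstant polynomial of degree at most~$4$.
We call the numbers $L(x_l)$ the \emph{arguments} of the step.
\end{remark}

\subsection{Realisation as a Flow}

\begin{theorem}\label{thm:flow}
If $\delta$ and $G$ are small enough, then for every $g\in G$ and every $C^\infty$ cutoff $\chi\in\Cut$ there is a $C^\infty$ vector field $Y$ with the following properties.
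\begin{enumerate}
\item $\|Y-X\|_{C^r}<\varepsilon$, the two fields have the same equilibria, and they agree near them.
\item Every periodic orbit of $Y$, of period $T$, passes through the points of a cycle of weight at most~$CT$.
Its Poincar\'e map is the composition of the corresponding maps~$f_\beta$.
\end{enumerate}
\end{theorem}

\begin{proof}
The proof has four steps.
\begin{enumerate}
\item \emph{Local kicks.}
By~\eqref{eq:close}, for each route and each $i\geq1$ the map $y_i^-$ embeds~$Q$, and its image contains $H_i(\frac34Q)$.
On the interior of the latter set define
\[
\kappa=y_i^+\circ(y_i^-)^{-1}.
\]
On the interior $O^+$ of $\Sigma^+\cap B(2a)$ in an exit $\Sigma^+=D_k$, define $\kappa=g_k\circ p\circ h^{-1}$, extended as in Lemma~\ref{lem:predictors}.
All these maps are smooth and $o(1)$-close to the identity in~$C^r$.
They equal the identity where $\ell<-\frac14$, because $\rho_i=0$ there.

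\item \emph{The local kicks agree.}
Suppose that two routes define $\kappa$ at a point~$y$.
Truncate both lists at~$y$.
Each route gives a segment of the $X$-orbit ending at~$y$, and one segment contains the other.
The shorter one starts at a point of $\frac34\widetilde Q$, where $\widetilde Q$ is the ball of its route.
That point has $\ell>1$, so it is a listed crossing of the longer segment, say number~$l$.

Run the longer route from the point for which the last value of $y^-$ is~$y$.
By~\eqref{eq:close}, all values are $o(1)$-close to the crossings of the $X$-orbit.
Thus $x_l\in\widetilde Q$ and $\rho_l=1$, and by Lemma~\ref{lem:fibre} we may restart at~$x_l$.
Run the shorter route from $x_l$ as well.
A crossing that appears in only one of the two remaining lists has $\ell<-\frac12$.
Its $\rho$ vanishes, and by Lemma~\ref{lem:fibre} it may be deleted.
The two runs therefore end with the same $y^-$ and~$y^+$, and give the same $\kappa(y)$.

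If $y\in O^+$ is crossing number $i$ of a route, then the preceding crossing lies on the entrance of that saddle, by Lemma~\ref{lem:sections}.
Both have $\ell>2$, so $\rho_{i-1}=\rho_i=1$.
Hence $y_i^-=h(x_{i-1})$ and $y_i^+=g_k(p(x_{i-1}))$, and the definitions agree again.

\item \emph{The vector field.}
We now have one map $\kappa$ on a fixed open subset of the interior of~$D$.
Choose a smooth function $\zeta$, compactly supported in that subset and independent of the parameters, that equals $1$ near all the sets $H_i(\frac12Q)$, $i\geq1$, and $\Sigma^+\cap B(a)$.
Replace $\kappa$ by $\id+\zeta(\kappa-\id)$.

Take disjoint flow boxes $\varphi_{[-t_0,0]}(D_j)$ with coordinates $(t,y)$.
Let $\vartheta$ increase smoothly from $0$ near $-t_0$ to $1$ near~$0$.
In each box let $Y$ be the image of $X=\partial_t$ under the diffeomorphism
\[
(t,y)\longmapsto\bigl(t,\ y+\vartheta(t)(\kappa(y)-y)\bigr),
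\]
and put $Y=X$ elsewhere.
Then $\|Y-X\|_{C^r}=o(1)$, and the first assertion follows.
An orbit that would have arrived at $y\in D$ now arrives at $\kappa(y)$.

By~\eqref{eq:post}, a $Y$-orbit starting near the domain $\frac12Q$ of a route passes through $y_1^+,\dots,y_s^+$, since it receives no kick at unlisted sections.
As $\rho_s=1$, it ends at $y_s^+=f_\beta(x_0)\in D^{3/2}$.
For a block of the second kind the same conclusion follows from the definition of $\kappa$ on~$O^+$.
In both cases the journey takes time at least $cw_\beta$.

\item \emph{Periodic orbits.}
By Lemma~\ref{lem:sections}, every nonconstant $X$-orbit in $\Lambda$ meets~$D^2$; an orbit on a local stable manifold does so at the entrance.
By compactness and transversality, the $Y$-orbit through any point that is close to~$\Lambda$, and outside fixed small balls about the saddles, meets~$D^{3/2}$.
No periodic orbit stays in one of these balls.

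Remark~\ref{rk:Lambda} now shows that every periodic orbit of $Y$ meets~$D^{3/2}$, and does so only in $O^-$ or in the balls~$\frac12Q$.
It avoids the stable manifolds of the saddles, so each such point lies in the domain of a block.
Give each of these points one such block, and follow the blocks.
We eventually obtain a cycle, but it may go round the orbit more than once.

We bound the number of turns.
If the cycle makes $k$ turns before it first repeats a point, then it visits distinct points, and any point of the orbit off the sections lies on $k$ of its steps, counted with multiplicity.
A step meets no section twice, so it starts within the last $J$ crossings before that point, where $J$ is the number of sections.
Hence $k\leq J$, and the weight is at most $JT/c$.
The composition of the maps $f_\beta$ is the Poincar\'e map of the orbit traversed $k$ times, and this is how the second assertion is to be read.
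\qedhere
\end{enumerate}
\end{proof}

From now on the polynomials and $G$ are fixed, and only $\chi$ and $g$ vary.

\section{Nondegeneracy}\label{sec:generic}

We now show that the parameter $g$ controls chains of every length, however high the degree of the cutoff.
As in~\cite{Ka99}, it is enough to find one good complex parameter.
Ours is a singular one at which the steps decouple, in the spirit of the anti-integrable limit~\cite{AA}.

\begin{theorem}\label{thm:generic}
Let $\chi\in\Cut$ be a spline with set of knots~$Z$.
For almost every $g\in G$ the following holds.
\begin{enumerate}
\item In every chain, at most $d$ steps have an argument in~$Z$.
\item Every cycle is nondegenerate and has no argument in~$Z$.
\end{enumerate}
\end{theorem}

\begin{proof}
A \emph{branch} of a block is obtained by choosing one polynomial piece of $\chi$ for each argument.
On a branch, $z_i=F_i(x_0,\dots,x_{i-1})$ with polynomial~$F_i$.
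Let $\Gamma$ be the closure in $(\PP^1)^{2sd}$ of the complex graph
\[
\bigl\{\,(x_0,\dots,x_{s-1};z_1,\dots,z_s):z_i=F_i(x_0,\dots,x_{i-1})\,\bigr\}.
\]
It is irreducible of dimension~$sd$.
Let $S\subset\Gamma$ consist of the points where a coordinate is infinite or an argument lies in~$Z$.
Then $S$ is a closed subvariety of dimension less than~$sd$, and $\Gamma\setminus S$ is smooth.

Fix a sequence of $N$ branches with matching labels, either open or cyclic.
A chain or cycle with these branches gives a point of $\Gamma_1\times\dots\times\Gamma_N$ that solves the equations $x_i=g_{j_i}(z_i)$.
Here $x_s$ means the $x_0$ of the next step, and in the open case the last such equation is absent.
There are $d\sum_ts_t$ scalar equations in the cyclic case, and $d$ fewer in the open case.
Each scalar coordinate occurs in at most one of them.

Each scalar equation says that a form of bidegree $(1,1)$ on $\PP^1\times\PP^1$ vanishes.
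The form depends only on the label $j$ and the coordinate index $e\in\{1,\dots,d\}$.
Allow arbitrary nonzero complex forms, so that the parameter ranges over a product $\mathcal P$ of copies of~$\PP^3$.

In the open case, call a parameter \emph{bad} if some solution has more than $d$ of its components in the sets~$S_t$.
In the cyclic case, call it bad if some solution has a component in some~$S_t$, or otherwise has singular Jacobian.
In both cases the offending pairs of a solution and a parameter form a Zariski closed set.
The $\Gamma_t$ are projective, so the bad parameters form a Zariski closed subset of~$\mathcal P$.

We claim that it is a proper subset.
Consider the forms
\begin{equation}\label{eq:degenerate}
(x-u_{je})(z-v_{je}),\qquad u_{je},v_{je}\in\CC .
\end{equation}
They assign a \emph{special value} to every coordinate of a branch: $u_{je}$ to an $x$-coordinate and $v_{je}$ to a $z$-coordinate.
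For a set $I$ of coordinates of that branch, let $\pi_I$ be the projection onto them and $c_I$ the vector of their special values.
The labels in a block are distinct, so the entries of $c_I$ vary independently.
By a dimension count and Sard's theorem, we can therefore choose $u$ and $v$ so that, for each of the $N$ branches and each~$I$,
\begin{itemize}
\item $c_I\notin\pi_I(\Gamma)$ if $|I|>sd$;
\item $c_I\notin\pi_I(S)$, and $c_I$ is a regular value of $\pi_I$ on $\Gamma\setminus S$, if $|I|=sd$.
\end{itemize}

Take a solution for this parameter.
Let $I_t$ be the set of coordinates of its $t$th component that take their special values, and let $\sigma$ be the number of components in the sets~$S_t$.
Then
\[
\sum_t|I_t|\leq d\sum_ts_t-\sigma .
\]
By~\eqref{eq:degenerate}, each equation contributes at least one coordinate to the left side.
In the open case this gives $\sigma\leq d$.
In the cyclic case it gives $\sigma=0$ and $|I_t|=s_td$, and exactly one factor of each form vanishes.
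Up to nonvanishing factors, the equations near the solution are then $\pi_{I_t}=c_{I_t}$ for $t=1,\dots,N$.
Their Jacobian is nonsingular, which proves the claim.

A proper subvariety of $\mathcal P$ meets the real ball $G$ in a null set, and there are countably many sequences of branches.
So almost every $g\in G$ is bad for none of them.
Every chain follows some sequence of branches, where either adjacent piece may be used at a knot.
This proves the statements about~$Z$.
Near a cycle the method thus agrees with its branches.
Eliminating the intermediate variables shows that the Jacobian is nonsingular exactly when the cycle is nondegenerate.
\end{proof}

\section{Counting Periodic Orbits}\label{sec:count}

It remains to pass from splines to a smooth cutoff without losing the exponential bound.
The use of sets that orbits rarely visit is suggested by the small sets of Shub and Weiss~\cite{SW} and Lindenstrauss~\cite{Li}.

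\subsection{A Smooth Cutoff}

The point of the next lemma is that the degree does not depend on the width of the smoothing.

\begin{lemma}\label{lem:smoothing}
Let $\chi$ be a $C^q$ spline and $W$ a neighbourhood of its knots.
There are $C^{q+1}$ splines, arbitrarily $C^q$-close to~$\chi$, that differ from it only on a compact subset of~$W$.
They have twice as many knots, all in~$W$, and their degree exceeds that of $\chi$ by at most $2q+3$.
\end{lemma}

\begin{proof}
Near a knot $t_*$, write $\chi=P+R\,\mathbf 1_{t>t_*}$ with polynomials $P$ and~$R$, where $R$ vanishes to order $q+1$ at~$t_*$.
Let $\theta$ be the $C^{q+1}$ function that equals $0$ on $(-\infty,-1]$, equals $1$ on $[1,\infty)$, and is a polynomial of degree $2q+3$ in between.
Replace the indicator function by $\theta((t-t_*)/\eta)$.
The change is $O(\eta)$ in~$C^q$.
\end{proof}

Applying the lemma repeatedly to $\chi_0$ gives splines $\chi_k$ of class $C^{r+k}$.
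Their degrees and numbers of pieces are bounded by numbers $\Delta_k\geq2$ that are known before any width is chosen.
Put
\begin{equation}\label{eq:nk}
n_k=\bigl\lceil 2^k\log_2\Delta_{k+1}\bigr\rceil .
\end{equation}

\begin{proposition}\label{pro:cutoff}
There are $g\in G$, a $C^\infty$ cutoff $\chi\in\Cut$, splines $\chi_k$ as above, and open sets $W_0\supset W_1\supset\cdots$ such that the following holds for each $k\geq0$.
\begin{enumerate}
\item The knots of $\chi_k$ and the support of $\chi-\chi_k$ lie in~$W_k$.
\item In a chain of weight at most $n_k$, at most $d$ steps have an argument in~$\overline{W_k}$.
\item Every cycle of weight at most $n_k$ is nondegenerate and has no argument in~$\overline{W_k}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $W_{-1}=(0,1)$, and suppose that $\chi_k\in\Cut$ has been chosen, with knots in~$W_{k-1}$.
Theorem~\ref{thm:generic} provides a parameter $g^{(k)}$ for~$\chi_k$, as close to the preceding parameter as we wish.

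There are finitely many sequences of blocks of weight at most~$n_k$, and their domains are compact.
Hence the last two assertions hold for $(\chi_k,g^{(k)})$ if $W_k$ is a small enough neighbourhood of the knots.
We also require $\overline{W_k}\subset W_{k-1}$.
By the same compactness, these assertions persist on a closed ball about $(\chi_k,g^{(k)})$ in $\Cut\times G$, where $\Cut$ carries the $C^1$ distance.
Now obtain $\chi_{k+1}$ from Lemma~\ref{lem:smoothing} with $W=W_k$.

Make the successive changes so small that the $g^{(k)}$ converge, that all later pairs stay in the interior of each ball already chosen, and that $\|\chi_{k+1}-\chi_k\|_{C^{r+k}}\leq2^{-k-1}$.
Then the $\chi_k$ stay in $\Cut$ and converge to a $C^\infty$ function~$\chi$.
The limit pair lies in all the balls.
Finally, $\chi-\chi_k$ is supported in the union of $\overline{W_{k+1}}$ and the support of $\chi_{k+1}-\chi_k$.
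\end{proof}

\subsection{The Exponential Bound}

We use B\'ezout's inequality: a square system of complex polynomial equations has at most as many isolated solutions as the product of its degrees~\cite[\S\,12.3]{Fu}.

\begin{proposition}\label{pro:count}
For the pair $(\chi,g)$ of Proposition~\ref{pro:cutoff}, all cycles are nondegenerate, and at most $C^n$ of them have weight~$n$.
\end{proposition}

\begin{proof}
Nondegeneracy holds because $n_k\to\infty$.
Consider a cycle of weight~$n$.
Define the \emph{level} $k_t$ of its $t$th step as the least $k\geq0$ such that no argument of that step lies in~$W_k$.
We claim that
\begin{equation}\label{eq:rare}
\#\{\,t:k_t>k\,\}\leq 3dn/n_k .
\end{equation}

If $n\leq n_k$, the left side is zero; in particular, all levels are finite.
Otherwise cut the cycle, from its start, into consecutive parts.
Each part is either a maximal chain of weight at most~$n_k$, or a single step of greater weight.
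Two consecutive parts together weigh more than~$n_k$, so there are at most $2n/n_k+1\leq3n/n_k$ parts.
Each contributes at most $d$ steps, which proves~\eqref{eq:rare}.

Summing over $k$ and using~\eqref{eq:nk}, we obtain
\begin{equation}\label{eq:sums}
\sum_tk_t\leq6dn,\qquad
\sum_t\log_2\Delta_{k_t}\leq(\log_2\Delta_0+6d)\,n .
\end{equation}

Near each argument of step~$t$, the cutoff agrees with one polynomial piece of~$\chi_{k_t}$.
Record the blocks, the levels and these pieces.
By Remark~\ref{rk:complexity} there are at most $C^n$ sequences of blocks of weight~$n$.
By~\eqref{eq:sums} there are at most $C^n$ sequences of levels, and for each of them at most $\prod_t\Delta_{k_t}^C\leq C^n$ choices of pieces.

Fix one record and clear the denominators of the M\"obius transformations in~\eqref{eq:closed}.
This gives a square polynomial system for the points $x_i$ of all the steps.
Step $t$ contributes boundedly many equations, each of degree at most $C^{w_t}\Delta_{k_t}$, where $w_t$ is its weight.
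A cycle with this record is a nonsingular solution, and hence an isolated complex solution.
By B\'ezout's inequality and~\eqref{eq:sums}, there are at most
\[
\prod_t\bigl(C^{w_t}\Delta_{k_t}\bigr)^C\leq C^n
\]
such cycles.
\end{proof}

\begin{theorem}\label{thm:main}
On every closed manifold $M$, there is a $C^\infty$-dense set of $C^\infty$ vector fields $Y$ with the following properties.
\begin{enumerate}
\item All equilibria are hyperbolic, and all periodic orbits are nondegenerate.
\item There is a constant $C$ such that $N_Y(T)\leq e^{CT}$ for all $T>0$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $Y$ be the vector field that Theorem~\ref{thm:flow} associates with the pair in Proposition~\ref{pro:cutoff}.
Each periodic orbit of period at most $T$ gives a cycle of weight at most~$CT$, and distinct orbits give distinct cycles.
By Proposition~\ref{pro:count}, $N_Y(T)\leq Ce^{CT}$.
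The prefactor can be absorbed, because $N_Y(T)=0$ for small~$T$.

A repeated cycle is again a cycle, and is therefore nondegenerate.
Thus no eigenvalue of a linearised Poincar\'e map is a root of unity.
Since $r$ and $\varepsilon$ were arbitrary, the fields so obtained are $C^\infty$-dense.
\end{proof}

\begin{remark}
Smooth fields are dense among $C^r$ fields, so the theorem also gives density in the $C^r$ topology for every finite $r\geq1$.
\end{remark}

\section{Examples}\label{sec:examples}

We give one application, and then two examples that mark the limits of the theorem.

\subsection{Zeta Functions}

Zeta functions of flows, as considered by Smale~\cite{Sm}, are built from products such as
\[
\prod_\gamma\bigl(1-e^{-\lambda T_\gamma}\bigr)^{-1},
\]
where $\gamma$ runs over the periodic orbits and $T_\gamma$ is the least period.
For the fields of Theorem~\ref{thm:main}, the sum $\sum_\gamma e^{-T_\gamma\operatorname{Re}\lambda}$ converges when $\operatorname{Re}\lambda>C$.
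For a dense set of flows the product is therefore holomorphic and nonzero in a half-plane.

\subsection{Limits of the Statement}

The suspension of a horseshoe has exponentially many periodic orbits, and so does every $C^1$-close flow.
The exponential bound therefore cannot be lowered.

For $2\leq r<\infty$, Kaloshin~\cite{Ka00} found open sets of $C^r$ diffeomorphisms in which, generically, the number of periodic points exceeds any prescribed sequence infinitely often.
Their suspensions show that ``dense'' cannot be replaced by ``residual'' in these topologies.

\section{Discussion}

The sliding method separates two tasks.
Whatever the predictors are, a complete slide erases the past, and this is why the local kicks fit together into a flow.
The predictors can then be chosen for their algebraic properties alone.

Several questions remain.
We obtain nondegenerate periodic orbits, but we do not exclude multipliers on the unit circle other than roots of unity.
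The constant $C$ depends on the degrees of the predictors, and we have no bound for it in terms of topological entropy.
The cutoff is not analytic, so the argument says nothing about analytic vector fields.

Finally, neither the slides nor the M\"obius transformations preserve a volume or a symplectic form.
The theorem therefore does not cover perturbations within the classes of volume-preserving, Hamiltonian or Reeb flows.
For those one would need structure-preserving slides, and a structure-preserving substitute for the parameter used in Theorem~\ref{thm:generic}.

\end{document}
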